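\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\SI}{\Sigma}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathsf e}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A Polyakov inequality for the Ising model]{A Polyakov inequality for the Ising model\\ via flat unitary connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every ferromagnetic Ising model on a graph in a closed surface is the critical model of an isoradial embedding, for a flat metric with cone singularities. Conformal field theory predicts that on fine graphs, its free energy differs from Baxter's local formula by a Liouville action with central charge $1/2$. We show that in every positive genus, one half of this prediction is an inequality which holds for all finite graphs and all couplings. Spanning trees satisfy the opposite inequality with central charge $-2$, and this constant is optimal. In particular, the logarithmic corrections of Cardy and Peschel, both the smooth and the conical one, are one-sided bounds with exactly the predicted coefficients.
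\end{abstract}

\maketitle

\section{Introduction}

The exact solutions of the two-dimensional Ising model express its critical free energy as a sum of local terms. Baxter~\cite{Bax} found such a formula for the graphs formed by the diagonals of a rhombic tiling of the plane, and Kenyon~\cite{Ken2} did the same for spanning trees. Both computations need the rhombi to fit together without curvature, which is impossible on a closed surface of genus $g\ge2$.

Cimasoni~\cite{Cim1} proposed to keep the critical weights and to give up this constraint. Let $G=(V,E)$ be a finite graph embedded in a closed connected oriented surface $\SI$ with all faces being discs, and let $V^*$ be its set of faces. Choose any angle $\theta_e\in(0,\pi/2)$ for each edge, and realize $e$ as the diagonal of a rhombus with unit sides and angle $2\theta_e$ at the ends of $e$. These rhombi define a flat metric on $\SI$, with some cone angle $\vartheta_x$ at each $x\in V\cup V^*$. The partition functions of the critical Ising model and of spanning trees are
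\[
Z(G)=\sum_{\mathsf s\in\{\pm1\}^V}\exp\Big(\sum_{e=(v,v')}J_e\,\mathsf s_v\mathsf s_{v'}\Big),\qquad
T(G)=\sum_{\substack{H\subset E\\ \text{spanning tree}}}\ \prod_{e\in H}\tan\theta_e,
\]
where $\sinh 2J_e=\tan\theta_e$. Note that all positive coupling constants arise in this way. With $L(\theta)=-\int_0^\theta\log|2\sin t|\,dt$ the Lobachevsky function, the local formula is
\[
F(G)=\frac2\pi\sum_{e\in E}\Big(\theta_e\log\tan\theta_e+L(\theta_e)+L(\tfrac\pi2-\theta_e)\Big),
\]
and what it fails to account for is measured by
\[
\widehat Z(G)=2^{-|V|/2}\,e^{-F(G)/2}\,Z(G),\qquad \widehat T(G)=e^{-F(G)}\,T(G).
\]

The motivation of~\cite{Cim1} was that this model should discretize a conformal field theory on $\SI$. Such a theory obeys Polyakov's formula~\cite{Pol}: if the metric is multiplied by $e^{2\sigma}$, then the partition function is multiplied by $e^{cS(\sigma)}$, where $c$ is the central charge and
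\[
S(\sigma)=\frac1{24\pi}\Big(\int_\SI|\nabla\sigma|^2+2\sum_{x\in V\cup V^*}(2\pi-\vartheta_x)\,\sigma(x)\Big)
\]
is the {\em Liouville action}. So if $G$ is fine and regular, and if the new metric is smooth and of unit size, one expects
\[
\log\widehat Z(G)\approx-\tfrac12\,S(\sigma)\qquad\text{and}\qquad\log\widehat T(G)\approx2\,S(\sigma).
\]
This includes the logarithmic corrections to the free energy predicted by Cardy and Peschel~\cite{C-P}. For spanning trees, asymptotics of this kind are known on regular lattices, in planar domains~\cite{Ken1} and on surfaces tiled by squares or equilateral triangles~\cite{Fin,I-K}. For the Ising model, the flat torus is well understood~\cite{Cim2,B-I}, while the logarithmic term on curved surfaces was studied numerically in~\cite{CS}. For dimers in higher genus, ratios of partition functions were analyzed in~\cite{Bas}. All of these works take a scaling limit along a well-behaved sequence of graphs.

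In this paper, we show that one half of the prediction needs neither a limit nor any regularity of the graph. Cut each rhombus into four triangles along its diagonals. We call a continuous function $\sigma\colon\SI\to\R$ {\em admissible\/} if it is affine on each triangle, $\sigma\le-1$, and $\|\sigma\|_\infty\|\nabla\sigma\|_\infty\le1$. We then set
\[
R(\sigma)=\sum_{\text{triangles }t}\Big(|\nabla\sigma|_t^3+\max_t|\sigma|e^{2\sigma}\Big).
\]
The first part of this remainder is of higher order than the Dirichlet energy. For rhombi of bounded shape, the second part is comparable to the area of the new metric, up to a logarithmic factor. Here is our main result.

\begin{thmintro}
There is an absolute constant $C$ such that for every graph $G$ in a surface of genus $g\ge1$, all angles $\theta_e$, and every admissible $\sigma$,
\begin{align*}
\log\widehat Z(G)&\ge-\tfrac12\,S(\sigma)-C\,R(\sigma)-g\log2,\\
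\log\widehat T(G)&\le\ \ 2\,S(\sigma)+C\,R(\sigma)+\log\|\sigma\|_\infty+C.
\end{align*}
\end{thmintro}

Constant functions $\sigma$ give bounds which only involve the genus and the number of edges.

\begin{thmintro}
For every graph $G$ in a surface of genus $g\ge2$ and all angles $\theta_e$, with $\ell=3+|E|/g$,
\[
\log\widehat Z(G)\ge-\frac{g-1}{12}\log\ell-Cg\log\log\ell,\qquad
\log\widehat T(G)\le\frac{g-1}{3}\log\ell+Cg\log\log\ell.
\]
\end{thmintro}

The main terms are $\frac{c}{12}\chi(\SI)\log\ell$ with $c=\frac12$ and $c=-2$, which is the Cardy-Peschel correction for a {\em smooth\/} metric. Thus no graph of a given genus can go beyond the smooth prediction. This is a discrete counterpart of the theorem of Osgood, Phillips and Sarnak~\cite{OPS} that metrics of constant curvature maximize the determinant of the Laplacian in their conformal class, at fixed area. Another choice of $\sigma$ gives the Cardy-Peschel correction for {\em conical\/} metrics, with arbitrary cone angles.

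\begin{thmintro}
Let $G_n$ be obtained from a graph $G$ in a surface of genus $g\ge1$ by dividing each rhombus into $n^2$ congruent rhombi, and set $\zeta=\frac1{12}\sum_x\big(\frac{\vartheta_x}{2\pi}-\frac{2\pi}{\vartheta_x}\big)$. As $n\to\infty$,
\[
\log\widehat Z(G_n)\ge-\tfrac12\,\zeta\log n-O(\log\log n),\qquad
\log\widehat T(G_n)\le2\,\zeta\log n+O(\log\log n).
\]
\end{thmintro}

When the rhombi are squares, the last bound is an equality by the work of Izyurov and Khristoforov~\cite{I-K}. It follows that the coefficient $2$ in the main theorem cannot be replaced by any other number (Remark~\ref{rem:sharp}). For the Ising model, our coefficients are the predicted ones, but we do not prove the reverse inequality.

The classical bounds valid for all graphs, such as those of Schrijver~\cite{Sch} for matchings and McKay~\cite{McK} for spanning trees in regular graphs, compare a graph with an infinite tree and do not see the surface. Our method is different, and uses no discrete complex analysis. We couple $N$ copies of the model to a random flat $U(N)$-connection, which does not increase the free energy per copy as $N\to\infty$. The average over the connection is a sum over Young diagrams attached to the points of $\SI$, and all of its terms turn out to be non-negative. Each term is therefore a lower bound. We choose diagrams whose slope is proportional to $\sigma$, and both the local formula and the Liouville action come out of their weight. Several ingredients are borrowed: the passage from spins to dimers~\cite{Dub,BdT}, the expansion of twisted Kasteleyn determinants in webs~\cite{DKS}, the character expansion of two-dimensional gauge theory~\cite{Mig,Wit}, and Csikv\'ari's inequality for double covers~\cite{Csi}.

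\medskip

Section~\ref{sec:model} translates both models into a problem on one triangulation of $\SI$. Section~\ref{sec:char} contains the character expansion, whose outcome is a variational inequality (Proposition~\ref{prop:var}). In Section~\ref{sec:Pol}, we evaluate this inequality and obtain the three theorems above (Theorems~\ref{thm:main}, \ref{thm:smooth} and~\ref{thm:cone}). The letter $C$ denotes absolute constants, which may change from line to line.

\section{Spins and trees on a flat surface}
\label{sec:model}

We first describe the triangulation which carries all our computations (Subsection~\ref{sub:tri}). We then compare the Ising model with its matchings (Subsection~\ref{sub:Ising}), and spanning trees with a family of random walks (Subsection~\ref{sub:tree}).

\subsection{The associated triangulation}
\label{sub:tri}

The diagonals of the rhombi cut $\SI$ into $4|E|$ right triangles, whose corners and edges we call {\em nodes\/} and {\em sides}. Each triangle has a node $v\in V$, a node $f\in V^*$, and a node at the center of a rhombus, which we denote by the corresponding $e\in E$. Orient its sides as $v\to e\to f\to v$. Call the triangle {\em white\/} if this cycle runs counterclockwise, and {\em black\/} otherwise. Each side $a$ lies in one triangle of each color, and runs from a node $a^-$ to a node $a^+$. For a function $\phi$ on the nodes, set $\dd\phi(a)=\phi_{a^+}-\phi_{a^-}$. Summing over the white triangles gives
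\begin{equation}
\label{equ:d}
\sum_a\dd\phi(a)=0.
\end{equation}

Let $\pi p_a$ be the angle opposite to the side $a$, and $w_a=\sin\pi p_a$ its length. For the sides $v\to e$, $e\to f$ and $f\to v$, the pair $(p_a,w_a)$ is respectively equal to
\[
(\tfrac12-\tfrac{\theta_e}\pi,\ \cos\theta_e),\qquad(\tfrac{\theta_e}\pi,\ \sin\theta_e),\qquad(\tfrac12,\ 1).
\]
A {\em matching\/} is a set $M$ of sides containing exactly one side of each triangle, and we identify it with its indicator function. We write $w(M)=\prod_{a\in M}w_a$ and $Z_{\mathrm{dim}}=\sum_Mw(M)$. The hypotenuses form a matching $M_0$, and
\begin{equation}
\label{equ:h}
p=M_0+\dd h,\qquad\text{where}\quad h_v=0,\quad h_e=\tfrac12-\tfrac{\theta_e}\pi,\quad h_f=\tfrac12.
\end{equation}
For any function $q$ on the sides and any node $x$, define
\[
\kappa_x(q)=1+\sum_{a\ni x}\big(q_a-\tfrac12\big),\qquad\Phi(q)=\sum_a\Big(q_a\log w_a+\frac1\pi L(\pi q_a)\Big).
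\]
At $q=p$, these are the curvature and the local formula. Indeed, with $\vartheta_e=2\pi$,
\begin{equation}
\label{equ:p}
\kappa_x(p)=1-\frac{\vartheta_x}{2\pi},\qquad\Phi(p)=F(G)+\sum_{e\in E}\log\cos\theta_e.
\end{equation}
We also set $\Lambda=\frac1\pi\sum_aL(\pi p_a)$.

Finally, a matching $M$ defines a directed graph $D_M\subset\SI$. It has one vertex for each $m\in M$, representing the two triangles that share $m$. It has one arc for each side $a\notin M$, crossing $a$ from its white to its black triangle. The faces of $D_M$ are discs, one around each node. Since $D_M$ is connected and has two incoming and two outgoing arcs at each vertex, it is strongly connected. We give an arc $a$ with origin $m$ the weight $A_a=w_a/w_m$, and write $A=A(M,w)$ for the weighted adjacency matrix. The definitions of $Z_{\mathrm{dim}}$ and $A$ make sense for arbitrary positive weights on the sides.

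\subsection{From spins to matchings}
\label{sub:Ising}

The following lemma is a crude form of the bosonization identities of~\cite{Dub,BdT}.

\begin{lemma}
\label{lemma:Ising}
We have $2\log\widehat Z(G)\ge\log Z_{\mathrm{dim}}-\Phi(p)-g\log4$.
\end{lemma}

\begin{proof}
A matching contains zero, one or two half-diagonals of each rhombus, and the two ways of containing two have total weight $\sin^2\theta_e+\cos^2\theta_e=1$. Let $H$ (resp. $H'$) be the set of edges whose rhombus contains exactly one matched half-diagonal, of type $e\to f$ (resp. $v\to e$). When turning around a vertex of $G$, the hypotenuses enter or leave the matching exactly when an edge of $H$ is crossed. Hence $H$ is an even subgraph of $G$, and likewise $H'$ is dual to an even subgraph of the dual graph. The pair $(H,H')$ determines the set of matched hypotenuses up to complementation, so
\begin{equation}
\label{equ:HH}
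Z_{\mathrm{dim}}\le2\sum_{H\cap H'=\emptyset}\ \prod_{e\in H}\sin\theta_e\prod_{e\in H'}\cos\theta_e.
\end{equation}
Fix one of the $4^g$ homology classes modulo $2$ for $H'$. Let $Z'$ be the Ising partition function with $J_e$ replaced by $-J_e$ on a representative of this class. Expand $Z(G)Z'$ as a sum over two spin configurations $\mathsf s,\mathsf s'$. For a fixed product $\mathsf s\mathsf s'$, the couplings cancel on a set $H'$ of the class and are doubled elsewhere, and each $H'$ occurs twice. Now perform the high-temperature expansion in $\mathsf s$, using $\cosh2J_e=1/\cos\theta_e$ and $\tanh2J_e=\sin\theta_e$. It shows that the contribution of the class to the right-hand side of~\eqref{equ:HH} is $2^{-|V|}Z(G)Z'\prod_e\cos\theta_e$. The high-temperature expansion also gives $Z'\le Z(G)$, and the lemma follows from~\eqref{equ:p}.
\end{proof}

\subsection{From trees to random walks}
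\label{sub:tree}

Let $z\in(0,1)$ be such that no $h_x+z$ is an integer, and set
\[
M^z=M_0+\dd\lfloor h+z\rfloor,\qquad w^z_a=\frac{w_a}{|2\sin\pi(h_{a^-}+z)|\,|2\sin\pi(h_{a^+}+z)|}.
\]
By~\eqref{equ:h}, the function $M^z$ takes values in $\{0,1\}$, so it is a matching. The random walks below are close in spirit to those of Kenyon and Sheffield~\cite{K-S}. Fix a white triangle, and let $m_0=m_0(z)$ be its side in $M^z$.

\begin{lemma}
\label{lemma:tree}
The matrix $A^z=A(M^z,w^z)$ is stochastic. If $\Delta(z)$ denotes the minor of $I-A^z$ obtained by deleting the row and column $m_0$, then
\[
\log\widehat T(G)\le\Lambda+\int_0^1\log\Delta(z)\,dz+C.
\]
\end{lemma}

\begin{proof}
The number $k_a=\frac14\big(\cot\pi(h_{a^-}+z)-\cot\pi(h_{a^+}+z)\big)$ has absolute value $w^z_a$, and is negative exactly when $a\in M^z$. These numbers add up to zero around each triangle, so $A^z$ is stochastic. Let $K$ be the adjacency matrix between white and black triangles, weighted by the $k_a$. Its row sums and column sums vanish. Therefore, all its minors of corank one have the same absolute value, namely
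\[
\mathcal K(z)=\Delta(z)\prod_{m\in M^z\setminus\{m_0\}}w^z_m.
\]
The side $a$ belongs to $M^z$ for $z$ in an arc of $\R/\Z$ of length $p_a$, with ends $-h_{a^\pm}$. The integral of $\log w^z_a$ over this arc is $p_a\log w_a+\frac2\pi L(\pi p_a)$, which is bounded by an absolute constant. Hence
\begin{equation}
\label{equ:K}
\int_0^1\log\mathcal K(z)\,dz\le\Phi(p)+\Lambda+\int_0^1\log\Delta(z)\,dz+C.
\end{equation}

Let us now index both the rows and the columns of $K$ by the hypotenuses, on which $k_a$ takes a single value $k$. Set $\mu_e=-k_{v\to e}/k$ and $\nu_e=-k_{e\to f}/k$, so that $\mu_e+\nu_e=1$ and $\nu_e/\mu_e=\tan\pi z\,\tan\theta_e$. Let $i,i'$ and $j,j'$ be the basis vectors given by the hypotenuses of the white and black triangles in the rhombus of $e$. The two corresponding rows of $K/k$ have exterior product
\[
(i-\mu_ej-\nu_ej')\wedge(i'-\mu_ej'-\nu_ej)=\mu_e\,(i-j)\wedge(i'-j')+\nu_e\,(i-j')\wedge(i'-j),
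\]
and the same decomposition holds for each row separately. So a principal minor of corank one of $K/k$ is the sum, over all $H\subset E$, of $\prod_{e\in H}\nu_e\prod_{e\notin H}\mu_e$ times the same minor of $I-\pi_H$. Here $\pi_H$ is the permutation of the hypotenuses which follows the boundary of a tubular neighborhood of the spanning subgraph $H$. The latter minor is $1$ if this boundary is connected, and $0$ otherwise. The sets $H$ which contribute include the spanning trees, and they all satisfy $|H|\equiv|V|-1\pmod 2$ by Euler's formula. All terms thus have the same sign, and
\[
\mathcal K(z)\ge|k|^{2|E|-1}\,|\tan\pi z|^{|V|-1}\prod_{e\in E}|\mu_e|\ T(G).
\]
Since $\int_0^1\log w^z_a\,dz=\log w_a$ and $\int_0^1\log|\tan\pi z|\,dz=0$, the logarithm of the right-hand side has mean $\sum_e\log\cos\theta_e+\log T(G)$. We conclude by~\eqref{equ:p} and~\eqref{equ:K}.
\end{proof}

\section{Twisted determinants and characters of $U(N)$}
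\label{sec:char}

By the previous section, we need lower bounds on $Z_{\mathrm{dim}}$ and on $\det(I-A)^{-1}$. We shall obtain them together, using a sign $\varepsilon$ equal to $-1$ in the first case and to $+1$ in the second. In this section, $M$ is any matching, the weights $w_a>0$ are arbitrary, and
\[
\mathcal Z=\begin{cases}Z_{\mathrm{dim}}/w(M)&\text{if $\varepsilon=-1$;}\\ \det(I-A)^{-1}&\text{if $\varepsilon=+1$.}\end{cases}
\]
In the second case, we assume that $A$ has spectral radius less than $1$.

\subsection{A variational inequality}

Let $X=(0,1)$ if $\varepsilon=-1$, and $X=\R\setminus[0,1]$ if $\varepsilon=+1$. Functions on $X$ are extended by zero to $\R$. We shall use the function
\[
u(s)=\varepsilon\log\Big|\frac s{1-s}\Big|\qquad(s\in X),
\]
and the bounded antisymmetric bilinear form on $L^2(\R)$ given by the Hilbert transform,
\[
B(\phi,\psi)=\mathrm{p.v.}\iint\frac{\phi(s)\,\psi(s')}{s'-s}\,ds\,ds'.
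\]

\begin{definition}
A {\em profile\/} is a bounded function $X\to\Z$ with bounded support, which is non-increasing on each component of $X$. A family $\xi=(\xi_x)$ of profiles indexed by the nodes is {\em compatible\/} with $M$ if $M(a)+\dd\xi(a)$ takes values in $\{0,1\}$ for every side $a$. Its {\em action\/} is
\[
\A(\xi)=\sum_a\log w_a\int\dd\xi(a)+\sum_aB(\xi_{a^-},\xi_{a^+})+\sum_x\kappa_x(M)\int\xi_x\,u.
\]
\end{definition}

\begin{proposition}
\label{prop:var}
If $g\ge1$, then $\log\mathcal Z\ge\A(\xi)$ for every family $\xi$ compatible with $M$.
\end{proposition}

The proof occupies the rest of this section. We shall bound the coefficients of a twisted determinant from above in a first lemma, and expand them with non-negative terms in a second one.

\subsection{Random flat connections}

A {\em connection\/} $\rho$ assigns a matrix $\rho_a\in U(N)$ to each arc of $D_M$. Let $A^\rho$ be the operator on $\bigoplus_{m\in M}\C^N$ which transports vectors along each arc $a$ by $A_a\rho_a$. For a node $x$, let $\rho_x$ be the clockwise holonomy around the face of $D_M$ containing $x$, based at some fixed corner. The arc $a$ is traversed forwards by $\rho_{a^-}$ and backwards by $\rho_{a^+}$.

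In each triangle, the two sides not in $M$ form a path from $m^+$ to $m^-$, where $m$ is the matched side. We call them its {\em first\/} and {\em second\/} sides. Let $n=(n_a)$ be a circulation on $D_M$ with values in the non-negative integers, and let $n_m$ be the total flow through the vertex $m$. Replace each arc $a$ by $n_a$ ordered parallel strands. At each vertex, order both the incoming and the outgoing strands by listing those of the first side first. A choice of permutations $\pi_m\in\mathfrak S_{n_m}$ then joins the strands into loops $\gamma$, and we set
\[
\Psi_n(\rho)=\frac1{\prod_an_a!}\sum_{(\pi_m)}\ \prod_m\varepsilon^{\pi_m}\prod_\gamma\tr\rho(\gamma).
\]
Here $\varepsilon^\pi$ is $1$ if $\varepsilon=+1$, and the signature of $\pi$ if $\varepsilon=-1$. Composing one $\pi_m$ with a transposition changes the number of loops by one. Hence, by the exponential formula, $\Psi_n(\rho)$ is the coefficient of $A^n=\prod_aA_a^{n_a}$ in
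\[
\det(I-A^\rho)^{-\varepsilon}=\exp\Big(\varepsilon\sum_{k\ge1}\frac{\tr(A^\rho)^k}k\Big),
\]
up to a sign which depends only on $n$ and is positive if $\varepsilon=+1$.

Fix a node $x_0$, a spanning tree of $D_M$, and a spanning tree of the dual graph which does not cross it. Exactly $2g$ arcs are used by neither tree. The matrices on the first tree, those on these $2g$ arcs, and the holonomies $(\rho_x)_{x\ne x_0}$ are free coordinates: each $\rho_a$ is a word in them, and under the Haar measure $d\rho$ they are independent and Haar distributed. We write $\EE$ for the expectation obtained by setting $\rho_x=I$ for all $x\ne x_0$. Up to a gauge transformation, the $\rho_a$ are then fixed words in $2g$ independent Haar matrices $U_1,\dots,U_{2g}$.

\begin{lemma}
\label{lemma:upper}
We have $\displaystyle\limsup_{N\to\infty}\frac1N\log\sup_n\big(A^n\,\EE|\Psi_n|\big)\le\log\mathcal Z$.
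\end{lemma}

\begin{proof}
If $\varepsilon=+1$, then $A^n|\Psi_n(\rho)|\le A^n\Psi_n(I)\le\mathcal Z^N$ for every $\rho$.

Let $\varepsilon=-1$. By Cauchy's formula, $w(M)^NA^n|\Psi_n(\rho)|$ is at most the mean of $|\det K|$ over all phases $(\varphi_a)$. Here $K$ is the block matrix between white and black triangles to which a side $a\notin M$ contributes $w_a\varphi_a\rho_a$, and a side $m\in M$ contributes $w_mI$. For $\eta>0$, we have $|\det K|\le e^Y$ with $Y=\frac12\tr\log(\eta^2+K^*K)$.

As a function of $(U_1,\dots,U_{2g})$, the variable $Y$ is $O(\sqrt N)$-Lipschitz for the Hilbert-Schmidt metric. On a product of copies of $U(N)$, a $\lambda$-Lipschitz function exceeds its mean by $t$ with probability at most $\exp(-Nt^2/C\lambda^2)$~\cite{M-M}. Therefore, $\EE e^Y=O(e^{\EE Y})$. Furthermore, the expected normalized trace of any non-trivial reduced word in the $U_i^{\pm1}$ tends to zero~\cite{Voi}. By polynomial approximation, $\EE Y/N$ converges to a limit $Y_\infty$, uniformly in the phases.

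Since free groups are residually finite $2$-groups, the same $Y_\infty$ is the limit of $Y/|Q|$ when the $U_i$ act by the regular representation of a suitable sequence of finite $2$-groups $Q$. In that case, $K$ is an adjacency matrix with phases of a cover $\widetilde\Gamma$ of the bipartite graph $\Gamma$ dual to the triangulation, and this cover is an iterated double cover. Let $\mathcal M_\eta$ be the weighted count of partial matchings, with a factor $\eta$ for each unmatched white vertex. Then
\[
\det(\eta^2+K^*K)=\sum_{|I|=|J|}\eta^{2(\dim K-|I|)}\,|\det K_{I,J}|^2\le\mathcal M_\eta(\widetilde\Gamma)^2.
\]
For a double cover $\Gamma''\to\Gamma'$ of bipartite graphs and any $\eta\ge0$, we have~\cite{Csi}
\begin{equation}
\label{equ:lift}
\mathcal M_\eta(\Gamma'')\le\mathcal M_\eta(\Gamma')^2.
\end{equation}
Indeed, a partial matching of $\Gamma''$ projects onto some doubled edges together with, say, $j$ paths and even cycles. This configuration has at most $2^j$ lifts, and splits in exactly $2^j$ ways into two partial matchings of $\Gamma'$. It follows that $Y_\infty\le\log\mathcal M_\eta(\Gamma)$, which tends to $\log Z_{\mathrm{dim}}$ as $\eta\to0$.
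\end{proof}

\subsection{Positivity of the character expansion}

Let $V_\lambda$ be the irreducible representation of $U(N)$ with highest weight $\lambda$, and let $\chi_\lambda$ and $d(\lambda)$ be its character and dimension. Given highest weights $\lambda=(\lambda_x)$ indexed by the nodes, set
\[
W_n(\lambda)=\int\Psi_n(\rho)\prod_x\chi_{\lambda_x}(\rho_x)\,d\rho.
\]
As $\prod_x\det\rho_x=1$, we may add a common integer to all entries and view the $\lambda_x$ as Young diagrams. For a box $b$ in row $i$ and column $j$, put $c(b)=\varepsilon(j-i)$. By a {\em strip}, we mean a skew diagram with at most one box in each column if $\varepsilon=+1$, and in each row if $\varepsilon=-1$. The numbers $c(b)$ of a strip are distinct. We say that $\lambda$ {\em interlaces\/} if $\lambda_{a^-}\subset\lambda_{a^+}$ for $a\notin M$, and $\lambda_{m^-}/\lambda_{m^+}$ is a strip for $m\in M$. We then write $[a]$ for the strip $\lambda_{a^+}/\lambda_{a^-}$.

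\begin{lemma}
\label{lemma:pos}
The number $W_n(\lambda)$ vanishes unless $\lambda$ interlaces and each $[a]$ has $n_a$ boxes. In that case,
\[
W_n(\lambda)=\frac{\prod_{m\in M}d(\lambda_{m^-})}{\prod_{a\notin M}d(\lambda_{a^+})}\ \prod_{t}\ \prod_{b\in[a_t],\ b'\in[a'_t]}\Big(1+\frac1{c(b')-c(b)}\Big)^{1/2}>0,
\]
where $a_t$ and $a'_t$ are the first and second sides of the triangle $t$.
\end{lemma}

\begin{proof}
Choose an isometric intertwiner $V_{\mu'}\to V_\mu\otimes\C^N$ whenever $\mu'/\mu$ is a single box. Composing them, each standard tableau $Q$ of shape $\nu/\mu$ with $r$ boxes gives an isometry $\iota_Q\colon V_\nu\to V_\mu\otimes(\C^N)^{\otimes r}$. These form an orthonormal basis of the space of intertwiners. By Schur-Weyl duality, the choices can be made so that $\mathfrak S_r$ acts in Young's orthogonal form~\cite{O-V}:
\[
\varepsilon\,s_k\iota_Q=\frac1{c_{k+1}-c_k}\,\iota_Q+\Big(1-\frac1{(c_{k+1}-c_k)^2}\Big)^{1/2}\iota_{s_kQ}.
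\]
Here $s_k=(k,k+1)$, and $c_k$ is the value of $c$ on the box numbered $k$. (For $\varepsilon=-1$, take as a model for each irreducible representation of the symmetric group the orthogonal form of the transposed diagram, tensored with the signature.)

Consider the orthogonal projection $\Pi=\frac1{r!}\sum_\pi\varepsilon^\pi\pi$. By Pieri's rule, it has rank one on the space of intertwiners if $\nu/\mu$ is a strip, and rank zero otherwise. For a strip, set
\[
\varpi(Q)=\prod_{k<l}\Big(1+\frac1{c_l-c_k}\Big).
\]
This is positive for standard tableaux, and zero for all other numberings of the boxes. Its sum over all numberings is $r!$, since multiplying this sum by the Vandermonde determinant gives an antisymmetric polynomial of the same degree as the latter. The orthogonal form shows that $\sum_Q\varpi(Q)^{1/2}\iota_Q$ is fixed by each $\varepsilon s_k$. Therefore,
\begin{equation}
\label{equ:Pi}
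\iota_{Q'}^*\,\Pi\,\iota_Q=\frac{\varpi(Q)^{1/2}\varpi(Q')^{1/2}}{r!}\ \mathrm{id}_{V_\nu}.
\end{equation}

Now, $\Psi_n$ is the contraction of the tensors $\rho_a^{\otimes n_a}/n_a!$ on the arcs with the tensors $n_m!\,\Pi$ at the vertices. In the integrand of $W_n(\lambda)$, the matrix $\rho_a$ acts forwards on $V_{\lambda_{a^-}}\otimes(\C^N)^{\otimes n_a}$ and backwards on $V_{\lambda_{a^+}}$. By Schur's orthogonality relations, its integration gives a factor $1/d(\lambda_{a^+})$ and a sum over standard tableaux $Q_a$ of shape $\lambda_{a^+}/\lambda_{a^-}$ with $n_a$ boxes. Each term leaves $\iota_{Q_a}$ at the end of the arc and $\iota_{Q_a}^*$ at its origin.

What remains at the vertex $m$ is $n_m!\tr(\iota_{Q'}^*\Pi\,\iota_Q)$. Here $Q$ and $Q'$ have shape $\lambda_{m^-}/\lambda_{m^+}$, and are the concatenations of the tableaux of the first and second sides in the black and white triangles of $m$. This trace vanishes unless the shape is a strip, in which case~\eqref{equ:Pi} gives the value $d(\lambda_{m^-})\varpi(Q)^{1/2}\varpi(Q')^{1/2}$. For a triangle $t$, the value of $\varpi$ on the concatenation is $\varpi(Q_{a_t})\varpi(Q_{a'_t})$ times $\prod_{b,b'}(1+1/(c(b')-c(b)))$. Each arc lies in two triangles, so it is left with the factor $\sum_{Q_a}\varpi(Q_a)/n_a!=1$.
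\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
A polynomial function $\psi$ on $U(N)$ satisfies $\psi(I)=\sum_\mu d(\mu)\int\psi\chi_\mu$, the sum being finite. Applying this in each coordinate $\rho_x$ with $x\ne x_0$, we get
\[
\EE\big[\Psi_n\,\chi_\mu(\rho_{x_0})\big]=\sum_{\lambda:\ \lambda_{x_0}=\mu}W_n(\lambda)\prod_{x\ne x_0}d(\lambda_x).
\]
All terms are non-negative by Lemma~\ref{lemma:pos}, and $|\chi_\mu|\le d(\mu)$. Hence every interlacing $\lambda$ satisfies
\begin{equation}
\label{equ:one}
A^n\,\EE|\Psi_n|\ge d(\lambda_{x_0})^{-2}\,A^n\,W_n(\lambda)\prod_xd(\lambda_x),
\end{equation}
where $n_a$ is the number of boxes of $[a]$.

We now build $\lambda$ from $\xi$. If $\varepsilon=-1$, let the $i$-th entry of $\lambda_x$ be $\xi_x(i/(N+1))$. If $\varepsilon=+1$ and $N$ is large, let its $j$-th entry be $\lfloor N\,|\{\xi_x\ge j\}|\rfloor$ and its $j$-th entry from the end be $-\lfloor N\,|\{\xi_x\le-j\}|\rfloor$ for $1\le j\le\max|\xi_x|$, all other entries being zero. In both cases, compatibility implies that $\lambda$ interlaces. For $a\notin M$, the function $\dd\xi(a)$ is the indicator of a finite union of intervals. Up to a translation independent of $a$, the values of $c$ on $[a]$ are the integers in these intervals dilated by $N$, with the endpoints moved by $O(1)$.

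Let us compute the logarithm of each factor in~\eqref{equ:one}, divided by $N$, as $N\to\infty$. Since $\dd\xi$ adds up to zero around each white triangle, $A^n$ gives the first term of $\A(\xi)$. Next, consider a triangle with nodes $x=m^+$, $x'$, $x''=m^-$. Its factors in Lemma~\ref{lemma:pos} are $(1+1/k)^{1/2}$ with $k\in\Z\setminus\{0,-1\}$, and $\log(1+1/k)=1/k+O(1/k^2)$. The errors add up to $O(\log N)$, so the triangle contributes
\[
\tfrac12B(\xi_{x'}-\xi_x,\ \xi_{x''}-\xi_{x'})=\tfrac12\big(B(\xi_x,\xi_{x'})+B(\xi_{x'},\xi_{x''})+B(\xi_{x''},\xi_x)\big).
\]
The sum over all triangles is the second term of $\A(\xi)$.

By Weyl's formula $d(\mu)=\prod_{i<j}\big(1+\frac{\mu_i-\mu_j}{j-i}\big)$, the limit of $\frac1N\log d(\lambda_x)$ is additive over the boundedly many columns ($\varepsilon=-1$) or non-zero rows ($\varepsilon=+1$). A column of length $Nr$ gives $\int_0^r\log\frac{1-s}s\,ds$, and a row of length $\pm Nr$ gives $\int_0^r\log\frac{1+s}s\,ds$. In both cases the limit is $D_x=\int\xi_xu$. Using $\sum_a\dd D(a)=0$, the dimensions other than $d(\lambda_{x_0})^{-2}$ contribute
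\[
\sum_xD_x+\sum_{m\in M}D_{m^-}-\sum_{a\notin M}D_{a^+}=\sum_xD_x+\sum_a\big(M(a)-\tfrac12\big)(D_{a^-}+D_{a^+}),
\]
which is the third term of $\A(\xi)$. Together with Lemma~\ref{lemma:upper}, this proves
\[
\log\mathcal Z\ge\A(\xi)-2D_{x_0}.
\]

To remove the last term, apply this inequality to the lifted data on a connected cyclic cover of $\SI$ of degree $2^k$, which exists since $g\ge1$. The action is multiplied by $2^k$ and $D_{x_0}$ is unchanged. The new value of $\log\mathcal Z$ is at most $2^k\log\mathcal Z$: for $\varepsilon=-1$ this is~\eqref{equ:lift} with $\eta=0$, and for $\varepsilon=+1$ it holds because a closed path has at most $2^k$ closed lifts. Divide by $2^k$ and let $k\to\infty$.
\end{proof}

\section{The Polyakov inequality}
\label{sec:Pol}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
For every graph $G$ in a surface of genus $g\ge1$, all angles $\theta_e$, and every admissible $\sigma$,
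\begin{align}
\log\widehat Z(G)&\ge-\tfrac12\,S(\sigma)-C\,R(\sigma)-g\log2,\label{equ:Z}\\
\log\widehat T(G)&\le\ \ 2\,S(\sigma)+C\,R(\sigma)+\log\|\sigma\|_\infty+C.\label{equ:T}
\end{align}
\end{theorem}

We associate to $\sigma$ a family of real functions on $X$ (Subsection~\ref{sub:y}). Rounding them to integers with a uniformly distributed shift gives profiles, whose mean action can be computed exactly (Subsections~\ref{sub:Z} and~\ref{sub:T}). The consequences are drawn in Subsection~\ref{sub:CP}.

\subsection{From a conformal factor to profiles}
\label{sub:y}

Let $\delta=\exp(-3\|\sigma\|_\infty)$. For $s\in X$, set
\[
\tilde u(s)=\varepsilon\log\Big|\frac{s-\varepsilon\delta}{1-\varepsilon\delta-s}\Big|,\qquad y_x(s)=-\frac{\sigma(x)}{2\pi^2}\,\tilde u(s),\qquad p(s)=p+\dd y(s).
\]
Each $y_x$ is decreasing on the components of $X$, and $|\tilde u|\le\min(|u|,\pi\|\sigma\|_\infty)$. Since $w_a$ is the length of $a$, admissibility gives
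\begin{equation}
\label{equ:small}
|\pi p_a(s)-\pi p_a|\le\tfrac12\sin\pi p_a.
\end{equation}
In particular, $0<p_a(s)<1$. The two central charges come from the classical integrals
\[
\int_Xu^2=\gamma\,\frac{\pi^2}3,\qquad\text{where $\gamma=1$ if $\varepsilon=-1$, and $\gamma=2$ if $\varepsilon=+1$.}
\]

\begin{lemma}
\label{lemma:S}
The quantity
\[
\mathcal I=\int_X\big(\Phi(p(s))-\Phi(p)\big)\,ds+\sum_x\kappa_x(p)\int y_x\,u
\]
satisfies $\mathcal I\ge-\gamma\,S(\sigma)-C\,R(\sigma)$.
\end{lemma}

\begin{proof}
All partial derivatives of $\Phi$ at $p$ are equal to $-\log2$, so the linear term of its Taylor expansion vanishes by~\eqref{equ:d}. The second derivatives are $-\pi\cot\pi p_a$, and the cotangent formula reads $\sum_a\cot(\pi p_a)\,\dd\sigma(a)^2=\int_\SI|\nabla\sigma|^2$. By~\eqref{equ:small}, the third derivatives are at most $C/w_a^2$ between $p$ and $p(s)$, while $|\dd\sigma(a)|\le w_a|\nabla\sigma|_t$ for $a\subset t$. Hence
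\[
\Phi(p(s))-\Phi(p)\ge-\frac{u(s)^2}{8\pi^3}\int_\SI|\nabla\sigma|^2-C\,|u(s)|^3R(\sigma),
\]
and the integral of the first term is $-\frac\gamma{24\pi}\int_\SI|\nabla\sigma|^2$. Next, $\int\tilde u\,u=\gamma\pi^2/3+O(\delta\log^2\delta)$. By~\eqref{equ:p}, the sum over $x$ is therefore $-\frac\gamma{12\pi}\sum_x(2\pi-\vartheta_x)\sigma(x)$, up to an error of at most $C|E|\,\|\sigma\|_\infty^3\,\delta\le C\,R(\sigma)$.
\end{proof}

The rounding will be handled by Fourier series. With $\ee(t)=e^{2\pi it}$, recall that
\begin{equation}
\label{equ:Fourier}
\lfloor t\rfloor=t-\frac12+\sum_{n\ne0}\frac{\ee(nt)}{2\pi in},\qquad\frac1\pi L(\pi t)=\sum_{n\ge1}\frac{\Im\ee(nt)}{2\pi n^2}.
\end{equation}
Let $\langle\phi,\psi\rangle=\int\overline\phi\psi$, and let $P$ be the orthogonal projection of $L^2(\R)$ onto the Hardy space of the upper half-plane. Its kernel is the Hardy space of the lower half-plane, and
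\begin{equation}
\label{equ:B}
B(\overline\phi,\psi)=-i\pi\big(\langle\phi,\psi\rangle-2\langle P\phi,P\psi\rangle\big).
\end{equation}
For $n\ge1$, define $\phi_{n,x}\in L^2(\R)$ as $\ee(ny_x)\mathbf 1_X$ if $\varepsilon=-1$, and as $\ee(ny_x)\mathbf 1_X-1$ if $\varepsilon=+1$. These functions almost lie in the kernel of $P$.

\begin{lemma}
\label{lemma:E}
We have $\|P\phi_{n,x}\|^2\le C\,|\sigma(x)|\,e^{2\sigma(x)}$. Consequently, the sum
\[
\mathcal E=\sum_a\sum_{n\ge1}\frac1{\pi n^2}\Im\Big(\ee(np_a)\,\langle P\phi_{n,a^-},P\phi_{n,a^+}\rangle\Big)
\]
satisfies $|\mathcal E|\le C\,R(\sigma)$.
\end{lemma}

\begin{proof}
Set $\beta=n|\sigma(x)|\ge1$. The function $\tilde u$ is the logarithm of a decreasing M\"obius map, so it continues analytically from $X$ to the lower half-plane with imaginary part in $(0,\pi)$. Thus $\Theta=\exp(i\beta\tilde u/\pi)$ is an analytic continuation of $\ee(ny_x)$ bounded by $1$. Its boundary values have modulus $e^{-\beta}$ on $\R\setminus X$, except on two intervals of length $\delta$.

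If $\varepsilon=+1$, then $\Theta-1=O(1/|s|)$ lies in the kernel of $P$, and differs from $\phi_{n,x}$ by $\Theta\mathbf 1_{[0,1]}$. Hence $\|P\phi_{n,x}\|^2\le2\delta+e^{-2\beta}$.

If $\varepsilon=-1$, then $\Theta-e^{-\beta}$ lies in the kernel of $P$. It differs from $\phi_{n,x}$ by $e^{-\beta}$ on $X$, by at most $2$ on the two small intervals, and by at most $e^{-\beta}\min(2,C\beta/r)$ at distance $r$ from $[-\delta,1+\delta]$. Hence $\|P\phi_{n,x}\|^2\le C(\delta+\beta e^{-2\beta})$.

It remains to note that $\delta\le e^{2\sigma(x)}$ and that $\beta e^{-2\beta}$ decreases on $[1,\infty)$. The bound on $\mathcal E$ follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The Ising model}
\label{sub:Z}

\begin{proof}[Proof of~\eqref{equ:Z}]
Take $\varepsilon=-1$ and $M=M_0$, so that $\mathcal Z=Z_{\mathrm{dim}}$. For $z\in(0,1)$, consider the profiles $\xi^z_x=\lfloor y_x+h_x+z\rfloor$. They are compatible with $M_0$, because $M_0+\dd(y+h)=p(s)$ takes values in $(0,1)$.

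The formula for $\A$ makes sense for real functions on $X$. By~\eqref{equ:d} and $\int u=0$, it is unchanged if a common constant is added to all of them. So~\eqref{equ:Fourier} and Parseval's identity give
\[
\int_0^1\A(\xi^z)\,dz=\A(y+h)+\sum_a\sum_{n\ge1}\frac1{2\pi^2n^2}\Re\Big(\ee(np_a)\,B\big(\overline{\phi_{n,a^-}},\phi_{n,a^+}\big)\Big).
\]
By~\eqref{equ:B} and~\eqref{equ:Fourier}, the double sum is equal to $\int_X\frac1\pi\sum_aL(\pi p_a(s))\,ds-\mathcal E$.

The first term of $\A(y+h)$ is $\int_X\sum_ap_a(s)\log w_a\,ds$, since $w(M_0)=1$. For the other two, put $Y_x=\int y_xu=B(y_x,\mathbf 1_X)$. The functions $y_x$ are proportional to each other, so
\[
B(y_{a^-}+h_{a^-},\ y_{a^+}+h_{a^+})=h_{a^+}Y_{a^-}-h_{a^-}Y_{a^+}=(Y_{a^-}+Y_{a^+})\,\dd h(a)-\dd(hY)(a).
\]
By~\eqref{equ:d} and~\eqref{equ:h}, the sum over $a$ is $\sum_x(\kappa_x(p)-\kappa_x(M_0))Y_x$. The third term of $\A(y+h)$ is $\sum_x\kappa_x(M_0)Y_x$. Altogether, Proposition~\ref{prop:var} yields
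\[
\log Z_{\mathrm{dim}}\ge\int_0^1\A(\xi^z)\,dz=\Phi(p)+\mathcal I-\mathcal E,
\]
and~\eqref{equ:Z} follows from Lemmas~\ref{lemma:Ising}, \ref{lemma:S} and~\ref{lemma:E}.
\end{proof}

\subsection{Spanning trees}
\label{sub:T}

\begin{proof}[Proof of~\eqref{equ:T}]
Take $\varepsilon=+1$. For $z$ as in Subsection~\ref{sub:tree}, set
\[
\xi^z_x=\lfloor y_x+h_x+z\rfloor-\lfloor h_x+z\rfloor.
\]
This is a profile, whose support has measure at most $\|\sigma\|_\infty/\operatorname{dist}(h_x+z,\Z)$. As in the previous proof, the family $\xi^z$ is compatible with $M^z$. Let $\A^z$ be its action for the matching $M^z$ and the weights $w^z$.

Let $r=\int|\dd\xi^z(m_0)|$, and multiply the weight of $m_0$ by $1+1/(1+r)$. The stochastic irreducible matrix $A^z$ becomes a matrix $A$ of spectral radius less than $1$, with $\det(I-A)=\Delta(z)/(2+r)$. The action decreases by at most $1$. Proposition~\ref{prop:var} therefore gives $\log\Delta(z)\le-\A^z+1+\log(2+r)$. By the bound on the supports, the mean of $\log(2+r)$ is at most $\log\|\sigma\|_\infty+C$. So Lemma~\ref{lemma:tree} implies
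\[
\log\widehat T(G)\le\Lambda-\int_0^1\A^z\,dz+\log\|\sigma\|_\infty+C.
\]
In view of Lemmas~\ref{lemma:S} and~\ref{lemma:E}, it remains to prove the identity
\begin{equation}
\label{equ:mean}
\int_0^1\A^z\,dz=\Lambda+\mathcal I-\mathcal E.
\end{equation}

Below, $\sum'$ is the sum over all sides $a$ and all $n\ge1$, and we abbreviate
\[
\tau_\pm=\ee(nh_{a^\pm}),\qquad\omega=\overline\tau_-\tau_+=\ee(np_a),\qquad\psi_\pm=\big(\ee(ny_{a^\pm})-1\big)\mathbf 1_X,\qquad\chi=\mathbf 1_{[0,1]}.
\]
Note that $\phi_{n,a^\pm}=\psi_\pm-\chi$. As functions of $z$, the quantities $\xi^z_{a^\pm}$, $M^z(a)$ and $\log w^z_a$ have means $y_{a^\pm}$, $p_a$ and $\log w_a$. Their $n$-th Fourier coefficients are
\[
\frac{\tau_\pm\psi_\pm}{2\pi in},\qquad\frac{\tau_+-\tau_-}{2\pi in}\qquad\text{and}\qquad\frac{\tau_++\tau_-}{2n}.
\]
We average the three terms of the action in turn.

In the first term, the coefficient of $\xi^z_x$ is $\sum_{a^+=x}\log w^z_a-\sum_{a^-=x}\log w^z_a$. The two sums have equally many terms, and $4w^z_a=|\cot\pi(h_x+z)|+O(1)$ near $z=-h_x$. So this coefficient is $O(|z+h_x|)$ there, which compensates for the size of the support and allows us to exchange the integrals in $s$ and $z$. By Parseval's identity and~\eqref{equ:d}, the mean of the first term is
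\begin{equation}
\label{equ:1}
\int_X\Big(\sum_a\dd y(a)\log w_a+{\sum}'\,\frac{\Im\big(\omega(\psi_++\overline\psi_-)\big)}{2\pi n^2}\Big)\,ds.
\end{equation}

For the second term, the map $z\mapsto\xi^z_x\in L^2(\R)$ is continuous away from $z=-h_x$, where its norm is $O(|z+h_x|^{-1/2})$. As $h_{a^-}\not\equiv h_{a^+}$ modulo $1$, the two arguments of $B$ are integrable and never singular at the same point. Parseval's identity thus holds with Abel summation. Since $B(y_{a^-},y_{a^+})=0$, Equation~\eqref{equ:B} gives the mean
\begin{equation}
\label{equ:2}
\int_X{\sum}'\,\frac{\Im\big(\omega\,\overline\psi_-\psi_+\big)}{2\pi n^2}\,ds-{\sum}'\,\frac{\Im\big(\omega\langle P\psi_-,P\psi_+\rangle\big)}{\pi n^2}.
\end{equation}
The second series converges absolutely by Lemma~\ref{lemma:E}. In the first one, summation and integration were exchanged by dominated convergence. Indeed, its Abel means are mixed second differences at $p_a$, with steps $y_{a^+}$ and $-y_{a^-}$, of the Abel means of $\frac1\pi L(\pi\,\cdot)$. As the latter are uniformly $C^2$ near $p_a$, these differences are uniformly $O(1/(1+s^2))$.

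For the third term, observe that $\int\psi_\pm u=B(\chi,\psi_\pm)=2\pi i\langle P\chi,P\psi_\pm\rangle$, because $\chi$ and $\psi_\pm$ have disjoint supports. The function $z\mapsto\int\xi^z_xu$ has only a logarithmic singularity, so Parseval's identity applies. With~\eqref{equ:d}, it gives the mean
\begin{equation}
\label{equ:3}
\sum_x\kappa_x(p)\int y_x\,u+{\sum}'\,\frac{\Im\big(\omega\langle P\chi,P\psi_+\rangle+\omega\langle P\psi_-,P\chi\rangle\big)}{\pi n^2}.
\end{equation}

Let us add up. On $X$, we have $\omega(\psi_++\overline\psi_-+\overline\psi_-\psi_+)=\ee(np_a(s))-\ee(np_a)$. So by~\eqref{equ:Fourier}, the integrals in~\eqref{equ:1} and~\eqref{equ:2} add up to $\int_X(\Phi(p(s))-\Phi(p))\,ds$, and the first sum in~\eqref{equ:3} completes this to $\mathcal I$. The two remaining series add up to
\[
{\sum}'\,\frac1{\pi n^2}\Im\Big(\omega\|P\chi\|^2-\omega\big\langle P(\psi_--\chi),P(\psi_+-\chi)\big\rangle\Big).
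\]
Since $\|P\chi\|^2=\frac12$, this is equal to $\Lambda-\mathcal E$. This proves~\eqref{equ:mean}, and with it Theorem~\ref{thm:main}.
\end{proof}

\subsection{The logarithmic terms of Cardy and Peschel}
\label{sub:CP}

We conclude with the two choices of $\sigma$ announced in the introduction.

\begin{theorem}
\label{thm:smooth}
For every graph $G$ in a surface of genus $g\ge2$ and all angles $\theta_e$, with $\ell=3+|E|/g$,
\[
\log\widehat Z(G)\ge-\frac{g-1}{12}\log\ell-Cg\log\log\ell,\qquad
\log\widehat T(G)\le\frac{g-1}{3}\log\ell+Cg\log\log\ell.
\]
\end{theorem}

\begin{proof}
Since $|E|\ge2g$, we have $\ell\ge5$, and the constant function $\sigma=-\frac12\log(\ell\log\ell)$ is admissible. It satisfies $R(\sigma)\le4g$. The Gauss-Bonnet formula $\sum_x(2\pi-\vartheta_x)=4\pi(1-g)$ gives $S(\sigma)=\frac{g-1}6\log(\ell\log\ell)$.
\end{proof}

Let us now divide each rhombus of $G$ into $n^2$ congruent ones, and dilate the metric by $n$. The corners of the small rhombi at even graph distance from $V$ are the vertices of an isoradial graph $G_n$, whose cone singularities are those of $G$.

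\begin{theorem}
\label{thm:cone}
Let $g\ge1$, $\alpha_x=\vartheta_x/2\pi$ and $\zeta=\frac1{12}\sum_{x\in V\cup V^*}(\alpha_x-\alpha_x^{-1})$. As $n\to\infty$,
\[
\log\widehat Z(G_n)\ge-\tfrac12\,\zeta\log n-O(\log\log n),\qquad
\log\widehat T(G_n)\le2\,\zeta\log n+O(\log\log n).
\]
\end{theorem}

\begin{proof}
Fix $r_0>0$ such that in the dilated surface, the discs of radius $2r_0n$ around the points $x\in V\cup V^*$ are disjoint standard cones. Let $r_x$ be the distance to $x$, truncated to the interval $[\log^2n,\,r_0n]$. Let $\sigma$ be the affine interpolation, on the triangles of $G_n$, of
\[
-\log(n\log n)+\sum_{x\in V\cup V^*}\big(\alpha_x^{-1}-1\big)\log\frac{r_x}{r_0n}.
\]
Then $-\sigma$ is everywhere of order $\log n$ and $\|\nabla\sigma\|_\infty=O(\log^{-2}n)$, so $\sigma$ is admissible for large $n$. Integration in polar coordinates gives $\int|\nabla\sigma|^3=O(1)$ and $\int e^{2\sigma}=O(\log^{-2}n)$, whence $R(\sigma)=O(1)$. At distance $r$ from $x$, the interpolation changes the gradient by $O(r^{-2})$, or by $O(r^{-1})$ next to the two circles of truncation. So it changes the Dirichlet energy by $O(1)$. Up to errors $O(\log\log n)$, we thus have
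\[
\sigma(x)=-\frac{\log n}{\alpha_x}\qquad\text{and}\qquad\int|\nabla\sigma|^2=2\pi\sum_x\frac{(1-\alpha_x)^2}{\alpha_x}\,\log n.
\]
Therefore $S(\sigma)=\zeta\log n+O(\log\log n)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
\label{rem:sharp}
Assume that all rhombi are squares and that $n$ is even. Izyurov and Khristoforov~\cite{I-K} proved that the logarithm of the product of the non-zero eigenvalues of the Laplacian on $G_n$ is equal to its bulk term plus $(2+2\zeta)\log n+O(1)$. By the matrix-tree theorem, this means that
\[
\log\widehat T(G_n)=2\,\zeta\log n+O(1).
\]
Now, $\zeta$ takes both signs in every genus $g\ge2$. It is positive for a graph with one vertex and one face, and becomes negative when enough leaves are attached to this vertex. So~\eqref{equ:T} fails if the coefficient of $S(\sigma)$ is replaced by any number other than $2$.
\end{remark}

\begin{remark}
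With all angles equal to $\pi/4$, Theorem~\ref{thm:smooth} states that a connected graph of fixed genus $g\ge2$ with $m$ edges has at most
\[
e^{2\mathsf Cm/\pi}\,m^{(g-1)/3+o(1)}
\]
spanning trees, where $\mathsf C$ is Catalan's constant. The polynomial factor is needed. Indeed, $\SI$ can be tiled by squares with five of them at each of $8(g-1)$ vertices~\cite{EEK}. By~\cite{I-K}, the subdivisions of this tiling achieve the exponent $3(g-1)/10$.
\end{remark}

\begin{remark}
On the flat torus, the critical Kac-Ward determinants are proportional to determinants of discrete Laplacians, and this proportionality fails for $g\ge2$~\cite{Cim1}. Theorem~\ref{thm:main} shows what remains of it in the presence of curvature:
\[
\log\frac{Z(G)^2}{2^{|V|}\,T(G)}\ge-3\,S(\sigma)-C\big(R(\sigma)+g\big)-\log\|\sigma\|_\infty.
\]
All our inequalities are one-sided, since they come from a single term of a positive sum. In particular, they do not identify the dependence of $\widehat Z(G)$ on the moduli of the Riemann surface. Conformal field theory predicts that the first bound of Theorem~\ref{thm:cone} is an equality, and hence that the coefficient $\frac{g-1}{12}$ in Theorem~\ref{thm:smooth} is approached by spreading the curvature over many cone points. We have not proved these two statements.
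\end{remark}

\begin{thebibliography}{99}

\bibitem{Bas} M. Basok. Dimers on Riemann surfaces and compactified free field. arXiv:2309.14522.

\bibitem{Bax} R. J. Baxter. Free-fermion, checkerboard and $Z$-invariant lattice models in statistical mechanics. {\em Proc. Roy. Soc. London Ser. A}, 404:1--33, 1986.

\bibitem{B-I} B. Bayraktaroglu and K. Izyurov. Critical Ising correlations on a torus. arXiv:2506.11324.

\bibitem{BdT} C. Boutillier and B. de Tili\`ere. Height representation of XOR-Ising loops via bipartite dimers. {\em Electron. J. Probab.}, 19, 2014.

\bibitem{C-P} J. L. Cardy and I. Peschel. Finite-size dependence of the free energy in two-dimensional critical systems. {\em Nuclear Phys. B}, 300:377--392, 1988.

\bibitem{Cim1} D. Cimasoni. The critical Ising model via Kac-Ward matrices. {\em Comm. Math. Phys.}, 316:99--126, 2012.

\bibitem{Cim2} D. Cimasoni. Kac-Ward operators, Kasteleyn operators, and s-holomorphicity on arbitrary surface graphs. arXiv:1307.2494.

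\bibitem{CS} R. Costa-Santos. Logarithmic corrections to the Ising model free energy on lattices with conical singularities. arXiv:cond-mat/0306396.

\bibitem{Csi} P. Csikv\'ari. Lower matching conjecture, and a new proof of Schrijver's and Gurvits's theorems. {\em J. Eur. Math. Soc.}, 19:1811--1844, 2017.

\bibitem{DKS} D. C. Douglas, R. Kenyon and H. Shi. Dimers, webs, and local systems. {\em Trans. Amer. Math. Soc.}, 377:921--950, 2024.

\bibitem{Dub} J. Dub\'edat. Exact bosonization of the Ising model. arXiv:1112.4399.

\bibitem{EEK} A. L. Edmonds, J. H. Ewing and R. S. Kulkarni. Regular tessellations of surfaces and $(p,q,2)$-triangle groups. {\em Ann. of Math.}, 116:113--132, 1982.

\bibitem{Fin} S. Finski. Spanning trees, cycle-rooted spanning forests on discretizations of flat surfaces and analytic torsion. {\em Math. Z.}, 301, 2022.

\bibitem{I-K} K. Izyurov and M. Khristoforov. Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces. {\em Comm. Math. Phys.}, 394:531--572, 2022.

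\bibitem{Ken1} R. Kenyon. The asymptotic determinant of the discrete Laplacian. {\em Acta Math.}, 185:239--286, 2000.

\bibitem{Ken2} R. Kenyon. The Laplacian and Dirac operators on critical planar graphs. {\em Invent. Math.}, 150:409--439, 2002.

\bibitem{K-S} R. Kenyon and S. Sheffield. Dimers, tilings and trees. {\em J. Combin. Theory Ser. B}, 92:295--317, 2004.

\bibitem{McK} B. D. McKay. Spanning trees in regular graphs. {\em European J. Combin.}, 4:149--160, 1983.

\bibitem{M-M} E. Meckes and M. Meckes. Spectral measures of powers of random matrices. {\em Electron. Commun. Probab.}, 18, 2013.

\bibitem{Mig} A. A. Migdal. Recursion equations in gauge field theories. {\em Sov. Phys. JETP}, 42:413--418, 1975.

\bibitem{O-V} A. Okounkov and A. Vershik. A new approach to representation theory of symmetric groups. {\em Selecta Math.}, 2:581--605, 1996.

\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak. Extremals of determinants of Laplacians. {\em J. Funct. Anal.}, 80:148--211, 1988.

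\bibitem{Pol} A. M. Polyakov. Quantum geometry of bosonic strings. {\em Phys. Lett. B}, 103:207--210, 1981.

\bibitem{Sch} A. Schrijver. Counting 1-factors in regular bipartite graphs. {\em J. Combin. Theory Ser. B}, 72:122--135, 1998.

\bibitem{Voi} D. Voiculescu. Limit laws for random matrices and free products. {\em Invent. Math.}, 104:201--220, 1991.

\bibitem{Wit} E. Witten. On quantum gauge theories in two dimensions. {\em Comm. Math. Phys.}, 141:153--209, 1991.

\end{thebibliography}

\end{document}
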